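\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\subset}{\subseteq}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\round}{round}
\def\TV{{\rm TV}}
\def\e{{\rm e}}
\def\calA{\mathcal{A}}
\def\calE{\mathcal{E}}
\def\calK{\mathcal{K}}
\def\calX{\mathcal{X}}
\def\calZ{\mathcal{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}

\numberwithin{equation}{section}

\begin{document}

\title{Noise-shaping quantization for arbitrary spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
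\maketitle

\begin{abstract}
We prove that a fixed alphabet, even a one-bit alphabet, suffices to make the quantization error exponentially small on an arbitrary closed set of frequencies, at a rate that depends only on the measure of the set. Suppose there are $K\geq 2$ levels at spacing $2$ and the samples are bounded by $A<K-1$. Set $\alpha=K-A$ and $\kappa=\alpha\,\e^{1/\alpha-1}>1$. For every summable reconstruction filter whose frequency response is supported in a set of measure $1/\lambda$, there is a causal quantizer with uniform error at most $5K\kappa^{-\lambda}$ times the $\ell^1$ norm of the filter. The base $\kappa$ exceeds $(K-A)/\e$, and no quantizer achieves a base larger than $K$. The proof rests on a dimension-free stability theorem, which also shows that every noise transfer polynomial of Mahler measure less than $\kappa$ has a stable quantization rule, whatever its degree. For one-bit quantization of bandlimited functions, we obtain error $O(2^{-0.278\lambda})$ in every dimension. The best published exponent on the line is about $0.102$. Greedy modulators that obey the classical $\ell^1$ stability criterion can guarantee only order $\lambda^{-1}$ for some spectra.
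\end{abstract}

\noindent {\bf Keywords:} Quantization, noise-shaping, $\Sigma\Delta$ modulation, beta-quantization, convex bodies, super-resolution

\medskip

\noindent {\bf MSC2020:} 94A12, 94A20, 52A40

\section{Introduction}

An oversampled analog-to-digital converter replaces bounded real samples $y_n$ by symbols $q_n$ from a small alphabet. The error $y-q$ is then large, but the decoder sees only a small part of it. Rounding each sample separately makes no use of this fact. {\it Noise-shaping quantizers} feed past errors back, in order to move the error to where the decoder does not look.

Two families of such quantizers have been studied in depth. {\it $\Sigma\Delta$ modulation} is designed for the usual decoder, which is convolution with a low-pass filter. For one-bit quantization of bandlimited functions at oversampling ratio $\lambda$, Daubechies and DeVore \cite{DD} obtained errors that decay faster than every power of $\lambda$. G\"unt\"urk \cite{G03} obtained $O(2^{-r\lambda})$, and Deift, G\"unt\"urk and Krahmer \cite{DGK} raised the exponent to $r\approx0.102$ for small amplitudes. This is the best published value that we know of. Metric entropy forces $r\leq1$, and Krahmer and Ward \cite{KW} refined this bound in terms of the amplitude. {\it Beta-quantization} was developed by Chou and G\"unt\"urk \cite{CG1,CG2} and applied to spectral super-resolution by G\"unt\"urk and Li \cite{GL}. With $K$ levels it comes close to the entropy bound $K^{-\lambda}$. However, it needs its own decoder, which is matched to the special noise transfer function $1-\beta z^m$.

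The exponential rates for both families come from one stability criterion, which asks for the feedback filter to be small in $\ell^1$. This is a severe restriction. In the linearized theory, where the alphabet is unbounded, the only constraint on the shape of the noise spectrum is its logarithmic integral \cite{GC}. It is natural to ask whether the same is true, up to a constant, for an actual finite alphabet.

Let us make the question precise. The alphabet is
\[
\calZ_K:=\{-K+1,-K+3,\dots,K-1\},\quad K\geq2,
\]
and the samples satisfy $|y_n|\leq A<K-1$. We are given a real filter $\varphi\in\ell^1(\Z)$ whose frequency response vanishes outside a closed set of measure $1/\lambda$. Nothing else is assumed about this set. The problem is to choose $q_n\in\calZ_K$ so that the distortion $\|\varphi*(y-q)\|_\infty$ is small for every input. Our answer is stated in terms of
\begin{equation}
\label{eq:kappa}
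\alpha:=K-A,\quad \theta:=\e^{1/\alpha-1},\quad\text{and}\quad\kappa:=\alpha\theta .
\end{equation}
Since $\alpha>1$, we have $\kappa>\max(1,\alpha/\e)$. We prove that for every such filter there is a causal quantizer with
\begin{equation}
\label{eq:main}
\|\varphi*(y-q)\|_\infty\leq5K\kappa^{-\lambda}\|\varphi\|_1 .
\end{equation}
Thus the accuracy of beta-quantization, up to a factor less than $\e$ in the base, is available for every convolutional decoder. More generally, we can prescribe different attenuations on different bands, subject only to a bound on the logarithmic integral. The quantizer has the form $q_n=\round(y_n+F(x_n))$, where $x_n$ is the state of a linear filter. It differs from a classical modulator in that $F$ is not linear: it locates the midpoint of a chord of a convex body. We call this {\it convex feedback}. Table \ref{table1} compares the resulting rates.

\begin{table}[h]
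\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
& $\ell^1$ criterion & convex feedback & entropy bound\\
\hline
one bit, low-pass & $2^{-0.102\lambda}$ \cite{DGK} & $2^{-0.278\lambda}$ & $2^{-\lambda}$\\
\hline
$K$ levels, any spectrum & $\lambda^{-1}$ at best & $\kappa^{-\lambda}$ & $K^{-\lambda}$\\
\hline
\end{tabular}
\caption{Error guarantees. The first row is for small amplitudes, and polynomial factors are omitted from the exponential rates.}
\label{table1}
\end{table}

The main work is done in Section \ref{sec:quan}. Theorem \ref{thm:body} there produces an invariant convex body under a determinant condition that does not depend on the dimension, and Theorem \ref{thm:stable} is the resulting stability criterion. Section \ref{sec:conv} proves \eqref{eq:main} and its extension to several bands, in Theorem \ref{thm:main}. Sections \ref{sec:band} and \ref{sec:sr} are independent of each other, and treat bandlimited functions and spectral super-resolution respectively. Section \ref{sec:lower} contains lower bounds for arbitrary quantizers and for those that obey the $\ell^1$ criterion.

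Our basic operation on convex bodies discards the short chords in a given direction and lengthens the others. It is due to Banaszczyk \cite{Ban}, who used it together with Gaussian measure to balance vectors. The recent solution of the Koml\'os conjecture by Guo, Fang and Lu (see \cite{KL}) belongs to the same circle of ideas, but is not used here. Our contribution is to show that this operation multiplies {\it volume} by at least $\kappa$ when it is applied at the right scale, and to control the scale by a fixed point argument. Invariant sets are a familiar tool for modulators of low order \cite{SGZ,Yil}. The closest result to Theorem \ref{thm:body} that we know of is due to Hare and Sidorov \cite{HS}, and its hypothesis deteriorates with the dimension (see Remark \ref{rem:HS}). We do not determine the optimal base, which lies between $\kappa$ and $K$. We also do not claim that $F$ can be evaluated efficiently.

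\section{Proposed quantization method}
\label{sec:quan}

\subsection{Basic notation}

Throughout, $K\geq2$ is an integer, $0\leq A<K-1$, and $\alpha,\theta,\kappa$ are given by \eqref{eq:kappa}. We write $\round(t)$ for an element of $\calZ_K$ nearest to $t$. A {\it causal quantizer} assigns to each input $(y_n)_{n\geq0}$ with $|y_n|\leq A$ a sequence $(q_n)_{n\geq0}$ in $\calZ_K$, where $q_n$ depends only on $y_0,\dots,y_n$. The error $w:=y-q$ is extended by zero to $n<0$, and it always satisfies $\|w\|_\infty\leq2K$.

Let $\T:=\R/\Z$, and let $|\Omega|$ be the Lebesgue measure of a set of frequencies $\Omega$. A {\it filter} is a real sequence $\varphi\in\ell^1(\Z)$. Its frequency response is $\hat\varphi(t):=\sum_n\varphi_ne^{-2\pi int}$, and $\supp\hat\varphi$ is the closed support. We let $\calK$ be the class of origin-symmetric compact convex subsets of $\R^d$ with nonempty interior, equipped with the Hausdorff metric. Sums of sets are Minkowski sums. A vector $v$ is {\it cyclic} for a matrix $T$ if $v,Tv,T^2v,\dots$ span the space.

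\subsection{Review of noise-shaping with linear feedback}
\label{sec:review}

Let $h=(h_k)_{k\geq0}$ be a real summable sequence with $h_0=1$, which we identify with the {\it noise transfer function} $\sum_kh_kz^k$. A noise-shaping quantizer seeks a bounded solution $u$ of $y-q=h*u$, where $u_n=0$ for $n<0$. The {\it greedy rule} is
\begin{equation}
\label{eq:greedy}
q_n:=\round\Big(y_n-\sum_{k\geq1}h_ku_{n-k}\Big),\quad u_n:=y_n-\sum_{k\geq1}h_ku_{n-k}-q_n .
\end{equation}
The classical stability criterion (e.g. \cite{G03,CGKSY}) is
\begin{equation}
\label{eq:l1}
\sum_{k\geq1}|h_k|\leq\alpha .
\end{equation}
By induction it implies $\|u\|_\infty\leq1$, and therefore $\|\varphi*(y-q)\|_\infty\leq\|\varphi*h\|_1$.

Beta-quantization is the case $h=1-\beta z^m$ with $1<\beta\leq\alpha$, see \cite[Lemma 2.1]{GL}. Its stability amounts to the fact that the interval $\Gamma=[-\beta,\beta]$ satisfies
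\[
\Gamma+[-A,A]\subset\beta^{-1}\Gamma+\calZ_K .
\]
We will replace $\Gamma$ by a convex body and $\beta^{-1}$ by a matrix.

\subsection{Invariant convex bodies}

Fix a nonzero $v\in\R^d$ and let $I_s:=\{tv\colon|t|\leq s\}$. For $C\in\calK$ and $s\geq0$, define
\[
C_s:=\{x\colon x+I_s\subset C\},\quad f_C(s):=\frac{\vol(C_s)}{\vol(C)},\quad\rho(C):=\max\{t\colon tv\in C\}.
\]
Passing from $C$ to $C_s+I_t$ discards the chords in the direction $v$ that are shorter than $I_s$, and for $t>s$ it lengthens the others. The first lemma estimates the net effect on the volume.

\begin{lemma}
\label{lem:volume}
Let $C\in\calK$ and $\rho:=\rho(C)$.
\begin{enumerate}[(a)]
\item The function $f_C$ is continuous and decreases strictly from $1$ to $0$ on $[0,\rho]$. On this interval, $f_C(s)\,C\subset C_s$.
\item For $0<s<\rho$ and $t\geq0$, we have
\[
\vol(C_s+I_t)\geq\Big(1+\frac ts\log\frac1{f_C(s)}\Big)f_C(s)\vol(C).
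\]
\end{enumerate}
\end{lemma}

\begin{proof}
After a linear change of variables, $v$ is the last coordinate vector. For $p\in\R^{d-1}$, let $\ell(p)$ be the length of the chord of $C$ above $p$. Then
\begin{equation}
\label{eq:chords}
\vol(C_s)=\int(\ell(p)-2s)_+\,dp ,
\end{equation}
where for $d=1$ the integral consists of a single term.

If $x\pm sv\in C$, then $-x\pm sv\in C$ by symmetry, and $sv\in C$ by convexity. Hence $\ell\leq2\rho$. This gives $(\ell-2s)_+\leq(1-s/\rho)\ell$, so that $f_C(s)\leq1-s/\rho$. Since $\pm\rho v\in C$, convexity also gives $(1-s/\rho)C\subset C_s$. Together these prove the inclusion in (a). They also show that $f_C$ is positive on $[0,\rho)$ and vanishes at $\rho$. Continuity and strict monotonicity now follow from \eqref{eq:chords}.

For (b), let $g$ be the measure of $\{p\colon\ell(p)\geq2s\}$, which is the projection of $C_s$. Adding $I_t$ lengthens each chord of $C_s$ by $2t$, so
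\[
\vol(C_s+I_t)=\vol(C_s)+2tg .
\]
By \eqref{eq:chords} and dominated convergence, the left derivative of $\vol(C_s)$ in $s$ is $-2g$. The set $\{(x,s)\colon s\geq0,\ x\in C_s\}$ is convex, so $\log f_C$ is concave on $[0,\rho)$ by the Brunn--Minkowski inequality \cite{Sch}. Its left derivative at $s$ is therefore at most its average slope on $[0,s]$. In other words,
\[
\frac{2g}{\vol(C_s)}\geq\frac1s\log\frac1{f_C(s)} .
\]
The last two displays prove (b).
\end{proof}

If $t=\alpha s$, the factor in Lemma \ref{lem:volume}(b) is largest when $f_C(s)=\theta$, and it then equals $\kappa$. The alphabet, however, requires $s=1$. We reconcile the two choices by defining
\[
s(C):=\min\big(1,f_C^{-1}(\theta)\big)\quad\text{and}\quad\Psi(C):=C_{s(C)}+I_{s(C)+\alpha-1}.
\]
Note that $0<s(C)<\rho(C)$.

\begin{lemma}
\label{lem:Psi}
The map $\Psi\colon\calK\to\calK$ is continuous, and for every $C\in\calK$,
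\begin{equation}
\label{eq:sandwich}
\theta C+I_{\alpha-1}\subset\Psi(C)\subset C+I_{\alpha-1}.
\end{equation}
If $s(C)<1$, then $\vol(\Psi(C))>\kappa\vol(C)$.
\end{lemma}

\begin{proof}
Let $s:=s(C)$. Since $f_C(s)\geq\theta$, Lemma \ref{lem:volume}(a) gives $\theta C\subset C_s$. We also have $C_s+I_s\subset C$, and \eqref{eq:sandwich} follows. If $s<1$, then $f_C(s)=\theta$ and $s+\alpha-1>\alpha s$. By Lemma \ref{lem:volume}(b),
\[
\vol(\Psi(C))>\Big(1+\alpha\Big(1-\frac1\alpha\Big)\Big)\theta\vol(C)=\kappa\vol(C).
\]

It remains to check continuity. Let $\rho:=\rho(C)$. The set $\{(x,s)\colon s\geq0,\ x\in C_s\}$ is convex and contains $(0,\rho)$, so
\[
\frac{\rho-s'}{\rho-s}\,C_s\subset C_{s'}\subset C_s\quad\text{for}\quad0\leq s\leq s'<\rho .
\]
Thus $s\mapsto C_s$ is continuous on $[0,\rho)$. Suppose now that $C^n\to C$ in $\calK$ and $s_n\to s<\rho$. There are $a_n\to1$ such that $a_n^{-1}C\subset C^n\subset a_nC$, and hence
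\[
a_n^{-1}C_{a_ns_n}\subset(C^n)_{s_n}\subset a_nC_{s_n/a_n}.
\]
It follows that $(C^n)_{s_n}\to C_s$. In particular, $f_{C^n}\to f_C$ pointwise on $[0,\rho)$. These functions are decreasing and $f_C$ is strictly decreasing, so $s(C^n)\to s(C)$. Taking $s_n=s(C^n)$ shows that $\Psi(C^n)\to\Psi(C)$.
\end{proof}

We can now prove the theorem on which all of our upper bounds depend.

\begin{theorem}
\label{thm:body}
Let $T$ be a real $d\times d$ matrix with spectral radius less than $1$ and $|\det T|\geq1/\kappa$, and let $v$ be cyclic for $T$. There exists $\Gamma\in\calK$ such that
\begin{equation}
\label{eq:invariant}
\Gamma+[-A,A]\,v\subset T\Gamma+\calZ_K\,v
\end{equation}
and
\begin{equation}
\label{eq:zonoid}
\Gamma\subset\Big\{\sum_{j\geq0}t_jT^jv\colon|t_j|\leq\alpha-1\Big\}.
\end{equation}
\end{theorem}

\begin{proof}
For $0<r\leq1$, let $Z_r:=\sum_{j\geq0}r^jT^jI_{\alpha-1}$. The series converges because of the assumption on the spectral radius, and $Z_r$ has nonempty interior because $v$ is cyclic. Hence $Z_r\in\calK$. We have $Z_r=rTZ_r+I_{\alpha-1}$, and $Z_1$ is the right hand side of \eqref{eq:zonoid}. Consider
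\[
\calX:=\{\Gamma\in\calK\colon Z_\theta\subset\Gamma\subset Z_1\}.
\]
Passing to support functions identifies $\calX$ with a nonempty convex set of continuous functions on the unit sphere. This set is compact by Blaschke's selection theorem \cite{Sch}. By Lemma \ref{lem:Psi}, the map $\Gamma\mapsto\Psi(T\Gamma)$ is continuous and takes $\calX$ into itself. Schauder's fixed point theorem provides a $\Gamma\in\calX$ with
\[
\Gamma=\Psi(C),\quad\text{where}\quad C:=T\Gamma .
\]

If $s(C)<1$, then Lemma \ref{lem:Psi} gives
\[
\vol(\Gamma)>\kappa\,|\det T|\vol(\Gamma)\geq\vol(\Gamma),
\]
which is impossible. Hence $s(C)=1$ and $\Gamma=C_1+I_\alpha$. Since $\alpha+A=K$ and $[-K,K]=[-1,1]+\calZ_K$, we conclude that
\[
\Gamma+I_A=C_1+I_1+\calZ_Kv\subset C+\calZ_Kv. \qedhere
\]
\end{proof}

\begin{remark}
\label{rem:HS}
Comparing volumes shows that \eqref{eq:invariant} forces $|\det T|\geq1/K$, so the determinant condition is sharp up to the factor $K/\kappa$. For $K=2$ and $A=0$, iterating \eqref{eq:invariant} shows that the self-affine set $\{\sum_{j\geq0}\pm T^jv\}$ contains $\Gamma$. This set therefore has nonempty interior whenever $|\det T|\geq\sqrt\e/2\approx0.824$. Hare and Sidorov \cite{HS} proved this under the condition $|\det T|\geq2^{-1/d}$, which is more restrictive for $d\geq4$. A threshold that tends to $1$ with $d$ would be of no use in Section \ref{sec:conv}, where $d$ is arbitrarily large.
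\end{remark}

\subsection{Noise-shaping with convex feedback}

Theorem \ref{thm:body} leads to the following quantizer.

\medskip
\noindent\fbox{\begin{minipage}{0.97\textwidth}
\noindent{\bf System parameters and assumptions:}
\begin{itemize}\itemsep-0.25em
\item a real $d\times d$ matrix $B$ with a cyclic vector $v$,
\item a number $\beta\geq1$ such that $\beta^d|\det B|\leq\kappa$ and all eigenvalues of $\beta B$ have modulus greater than $1$,
\item $T:=(\beta B)^{-1}$, and the body $\Gamma$ from Theorem \ref{thm:body},
\item for $x\in\Gamma$, the midpoint $F(x)$ of the interval $J(x):=\{t\colon x-tv\in T\Gamma\}$.
\end{itemize}
\noindent{\bf Encoding (quantization) stage:} starting from $x_0:=0$,
\begin{equation}
\label{eq:rule}
q_n:=\round\big(y_n+F(x_n)\big),\quad x_{n+1}:=B\big(x_n+(y_n-q_n)v\big).
\end{equation}
\end{minipage}}
\medskip

Theorem \ref{thm:body} applies here because $B$ and $T$ have the same invariant subspaces, so that $v$ is cyclic for $T$. When $d=1$, the function $F$ is linear and \eqref{eq:rule} is the greedy rule.

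\begin{proposition}
\label{prop:rule}
The recursion \eqref{eq:rule} defines a causal quantizer, and for every input, $x_n\in\Gamma$ for all $n\geq0$.
\end{proposition}

\begin{proof}
We have $x_0\in\Gamma$. Suppose $x_n\in\Gamma$. The set of real $q$ with $x_n+(y_n-q)v\in T\Gamma$ is the compact interval $y_n+J(x_n)$. By \eqref{eq:invariant}, it contains an element of $\calZ_K$. It therefore contains every element of $\calZ_K$ that is nearest to its midpoint, and in particular it contains $q_n$. Hence $x_{n+1}\in BT\Gamma=\beta^{-1}\Gamma\subset\Gamma$.
\end{proof}

As a first consequence, the $\ell^1$ norm in \eqref{eq:l1} can be replaced by the Mahler measure, at the price of replacing $\alpha$ by $\kappa$. For a polynomial $h(z)=\prod_i(1-b_iz)$, this is the quantity
\[
\mathfrak m(h):=\exp\int_\T\log|h(e^{2\pi it})|\,dt=\prod_i\max(1,|b_i|).
\]

\begin{theorem}
\label{thm:stable}
Let $h$ be a real polynomial of any degree with $h(0)=1$ and $\mathfrak m(h)<\kappa$. There is a causal quantizer for which the solution $u$ of $y-q=h*u$ is bounded, uniformly over all inputs.
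\end{theorem}

\begin{proof}
The product of the factors $1-b_iz$ with $|b_i|<1$ has a real causal summable inverse. We may therefore remove these factors and assume that all $|b_i|\geq1$. If no factor remains, there is nothing to prove. Otherwise, let $d$ be the degree of $h$ and $x_n:=(u_{n-1},\dots,u_{n-d})$. The equation $y-q=h*u$ reads
\[
x_{n+1}=Bx_n+(y_n-q_n)(1,0,\dots,0),
\]
where $B$ is the companion matrix with eigenvalues $b_i$. The vector $v:=B^{-1}(1,0,\dots,0)$ is cyclic and $|\det B|=\mathfrak m(h)$. Choose $\beta>1$ with $\beta^d\mathfrak m(h)\leq\kappa$, and apply Proposition \ref{prop:rule}.
\end{proof}

\begin{remark}
The Mahler measure also governs the data-rate theorem of control theory \cite{NE}. In that setting the controller may decode the transmitted symbols into arbitrary real inputs. Here the input itself must lie in $\calZ_K$ at every step.
\end{remark}

\section{Quantization for convolutional decoders}
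\label{sec:conv}

\subsection{Preliminaries}

We apply convex feedback to a periodized copy of the reconstruction filter. For a filter $\varphi$ and integers $N,R\geq1$, let
\[
\varphi^N_m:=\sum_{l\in\Z}\varphi_{m+lN}\quad\text{and}\quad\eta_R(\varphi):=\sum_{|i|\geq R}|\varphi_i|.
\]
Let $U$ be the shift on $N$-periodic sequences, $(Ux)_m:=x_{m+1}$. The discrete Fourier coefficients of $\varphi^N$ are the numbers $\hat\varphi(k/N)$. Hence the shifts of $\varphi^N$ span a space whose dimension $d_N(\varphi)$ is the number of residues $k$ with $\hat\varphi(k/N)\neq0$. Since the support is closed,
\begin{equation}
\label{eq:dim}
\limsup_{N\to\infty}\frac{d_N(\varphi)}N\leq|\supp\hat\varphi|.
\end{equation}

The next lemma explains why \eqref{eq:zonoid} is useful. The set on its right hand side is very thin along one coordinate, and that coordinate records the filtered error.

\begin{lemma}
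\label{lem:thin}
Let $\varphi$ be a filter, $\beta>1$ and $N\geq2R$. Let $w$ vanish for $n<0$ and satisfy $\|w\|_\infty\leq2K$. Suppose that for every $n\in\Z$, the sequence
\[
x_n:=\sum_{k<n}w_kU^{n-k}\varphi^N
\]
can be written as $\sum_{j\geq0}t_j\beta^{-j}U^{-j}\varphi^N$ with $|t_j|\leq K-1$. Then
\[
\|\varphi*w\|_\infty\leq2(K-1)\,\frac{\beta^{2R-N}\|\varphi\|_1+\eta_R(\varphi)}{1-\beta^{-N}}+4K\eta_R(\varphi).
\]
\end{lemma}

\begin{proof}
We first bound the entry of $x_n$ at position $-R$. By hypothesis,
\[
|(x_n)_{-R}|\leq(K-1)\sum_{j\geq0}\beta^{-j}|\varphi^N_{-R-j}|\leq(K-1)\sum_{i\in\Z}|\varphi_i|\sum_{\substack{j\geq0\\ j\equiv-R-i\ ({\rm mod}\ N)}}\beta^{-j}.
\]
If $|i|<R$, the smallest $j$ in the inner sum is $N-R-i>N-2R$. For all other $i$ we only use $j\geq0$. This gives
\begin{equation}
\label{eq:entry}
|(x_n)_{-R}|\leq(K-1)\,\frac{\beta^{2R-N}\|\varphi\|_1+\eta_R(\varphi)}{1-\beta^{-N}}.
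\end{equation}

Now fix $p\in\Z$ and let $n:=p+R$. For $i\in\Z$, let $\bar i$ be the representative of $i$ modulo $N$ in $(-R,N-R]$. By periodicity,
\[
(x_n)_{-R}-(x_{n-N})_{-R}=\sum_{n-N\leq k<n}w_k\varphi^N_{p-k}=\sum_{i\in\Z}\varphi_i\,w_{p-\bar i}.
\]
Since $\bar i=i$ for $|i|<R$, the last sum differs from $(\varphi*w)_p$ by at most $4K\eta_R(\varphi)$. It remains to apply \eqref{eq:entry} to both terms on the left.
\end{proof}

\subsection{Noise-shaping quantization for arbitrary spectra}

The following is our main result. We write $\log^+t:=\max(\log t,0)$.

\begin{theorem}
\label{thm:main}
Let $\varphi^{(1)},\dots,\varphi^{(m)}$ be filters, and let $\epsilon_1,\dots,\epsilon_m>0$ satisfy
\begin{equation}
\label{eq:budget}
\sum_{l=1}^m\big|\supp\hat{\varphi^{(l)}}\big|\,\log^+\frac1{\epsilon_l}<\log\kappa .
\end{equation}
There is a causal quantizer such that for every input and every $l$,
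\[
\|\varphi^{(l)}*(y-q)\|_\infty\leq4K\epsilon_l\|\varphi^{(l)}\|_1 .
\]
In particular, for every filter $\varphi$ with $|\supp\hat\varphi|\leq1/\lambda$, there is a causal quantizer such that for every input,
\[
\|\varphi*(y-q)\|_\infty\leq5K\kappa^{-\lambda}\|\varphi\|_1 .
\]
\end{theorem}

\begin{proof}
If $\epsilon_l>1/2$ or $\varphi^{(l)}=0$, then every quantizer satisfies the $l$-th bound. We discard these indices, and may assume that some index remains. Choose $R$ so large that
\begin{equation}
\label{eq:R}
8K\eta_R(\varphi^{(l)})<4\epsilon_l\|\varphi^{(l)}\|_1\quad\text{for all }l.
\end{equation}
For $\beta>1$, let $N_l:=\lceil\log(1/\epsilon_l)/\log\beta\rceil$. As $\beta\downarrow1$, we have $N_l\to\infty$ and $\beta^{-N_l}\to\epsilon_l$.

Let $U$ act as the shift on the direct sum, over $l$, of the spaces of real $N_l$-periodic sequences. Let $v$ be the vector whose $l$-th component is the $N_l$-periodization of $\varphi^{(l)}$. It is nonzero when $\beta$ is close to $1$. Our state space is the span of the orbit of $v$ under $U$, and $B$ is the restriction of $U$ to this space. Then $B$ is orthogonal and $v$ is cyclic for $B$. The dimension satisfies $d\leq\sum_ld_{N_l}(\varphi^{(l)})$, so \eqref{eq:dim} and \eqref{eq:budget} give
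\[
\limsup_{\beta\downarrow1}\ d\log\beta\leq\sum_l\big|\supp\hat{\varphi^{(l)}}\big|\log\frac1{\epsilon_l}<\log\kappa .
\]
Thus $\beta^d|\det B|\leq\kappa$ for all $\beta$ close to $1$, and the quantizer \eqref{eq:rule} is available.

Its states are $x_n=\sum_{k<n}w_kU^{n-k}v$, where $w=y-q$. By Proposition \ref{prop:rule} and \eqref{eq:zonoid}, each of them has the form $\sum_{j\geq0}t_j\beta^{-j}U^{-j}v$ with $|t_j|\leq\alpha-1\leq K-1$. Hence Lemma \ref{lem:thin} applies to each component, once $N_l\geq2R$. The bound that it gives is independent of the input, and as $\beta\downarrow1$ it tends to
\[
2(K-1)\,\frac{\epsilon_l\|\varphi^{(l)}\|_1+\eta_R(\varphi^{(l)})}{1-\epsilon_l}+4K\eta_R(\varphi^{(l)})\leq4(K-1)\epsilon_l\|\varphi^{(l)}\|_1+8K\eta_R(\varphi^{(l)}).
\]
By \eqref{eq:R}, this is strictly less than $4K\epsilon_l\|\varphi^{(l)}\|_1$. Any $\beta$ sufficiently close to $1$ therefore proves the first claim. The second is the case $m=1$ and $\epsilon_1=\frac54\kappa^{-\lambda}$.
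\end{proof}

\begin{remark}
When the bands are disjoint, the left hand side of \eqref{eq:budget} is the logarithmic integral of the prescribed attenuation. The number of bands, their positions and the orders of the filters do not enter the condition.
\end{remark}

\section{Quantization for bandlimited functions}
\label{sec:band}

\subsection{Preliminaries}

Theorem \ref{thm:main} does not depend on the shape of the spectrum, so it passes to any dimension without loss. We scan a large box line by line, which turns a filter in $D$ variables into a filter in one variable with many narrow bands.

\begin{lemma}
\label{lem:scan}
Let $D\geq1$, and let $\varphi\in\ell^1(\Z^D)$ be real, with frequency response supported in a closed subset of $\T^D$ of measure at most $1/\lambda$. For every $y\colon\Z^D\to[-A,A]$, there is a $q\colon\Z^D\to\calZ_K$ with
\[
\|\varphi*(y-q)\|_\infty\leq5K\kappa^{-\lambda}\|\varphi\|_1 .
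\]
\end{lemma}

\begin{proof}
For odd $W$, define $\chi(n):=n_1+Wn_2+\dots+W^{D-1}n_D$. This homomorphism maps the box $Q_W:=\{n\colon\|n\|_\infty<W/2\}$ bijectively onto an interval of integers. Let $\psi_j:=\sum_{\chi(k)=j}\varphi_k$. Then
\[
\|\psi\|_1\leq\|\varphi\|_1\quad\text{and}\quad\hat\psi(t)=\hat\varphi(t,Wt,\dots,W^{D-1}t).
\]
For each fixed $k\neq0$, we have $\chi(k)\neq0$ when $W$ is large. By Weyl's criterion, the curve $(t,Wt,\dots,W^{D-1}t)$ equidistributes in $\T^D$ as $W\to\infty$. Since the support of $\hat\varphi$ is closed, $\limsup_W|\supp\hat\psi|\leq1/\lambda$. Hence $\psi$ satisfies \eqref{eq:budget} with $\epsilon=\frac54\kappa^{-\lambda}$ for all large $W$.

Feed the samples in $Q_W$ to the quantizer of Theorem \ref{thm:main} in the order given by $\chi$, followed by zeros. This defines $q^W$ on $Q_W$. It also defines an error sequence $w$ on $\Z$ with $w_{\chi(n)}=y_n-q^W_n$ for $n\in Q_W$. Since $(\psi*w)_{\chi(p)}=\sum_k\varphi_kw_{\chi(p-k)}$, for every $p\in\Z^D$ we have
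\[
\Big|\sum_{k\colon p-k\in Q_W}\varphi_k\,(y-q^W)_{p-k}\Big|\leq5K\kappa^{-\lambda}\|\varphi\|_1+2K\sum_{k\colon p-k\notin Q_W}|\varphi_k| .
\]
The alphabet is finite, so $q^W$ converges pointwise along a subsequence. By dominated convergence, the limit satisfies the claimed bound.
\end{proof}

\subsection{Noise-shaping quantization in any dimension}

Let $g$ be a real Schwartz function on $\R^D$ whose Fourier transform is supported in a compact set $\Omega$ of positive measure. Let $f$ be a bounded continuous real function whose spectrum lies in the interior of $\{\hat g=1\}$. If $\delta\Omega\subset(-1/2,1/2)^D$, the sampling theorem states that
\[
f(t)=\delta^D\sum_{n\in\Z^D}f(\delta n)\,g(t-\delta n).
\]
The oversampling ratio, measured against the volume of the spectrum, is $\lambda:=1/(\delta^D|\Omega|)$.

\begin{theorem}
\label{thm:band}
There exists $\delta_0>0$, depending only on $g$, such that the following holds. For every $0<\delta\leq\delta_0$ and every $f$ as above with $\|f\|_\infty\leq A$, there are $q_n\in\calZ_K$ with
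\[
\sup_{t\in\R^D}\Big|f(t)-\delta^D\sum_{n\in\Z^D}q_n\,g(t-\delta n)\Big|\leq20K\,\|g\|_{L^1}\,\kappa^{-\lambda}.
\]
\end{theorem}

\begin{proof}
Let $\varphi_n:=\delta^Dg(\delta n)$. By Poisson summation, $\hat\varphi$ is supported in $\delta\Omega$ modulo $\Z^D$, which has measure at most $1/\lambda$. For small $\delta$ we also have $\|\varphi\|_1\leq2\|g\|_{L^1}$. Apply Lemma \ref{lem:scan} to $y_n:=f(\delta n)$. The reconstruction error
\[
E(t)=\delta^D\sum_n(y_n-q_n)\,g(t-\delta n)
\]
then satisfies $|E(\delta p)|\leq10K\|g\|_{L^1}\kappa^{-\lambda}$ for all $p\in\Z^D$. The function $E$ is bounded and has spectrum in $\Omega$. If $\Omega$ lies in the ball of radius $b$ about the origin, Bernstein's inequality gives $\|\nabla E\|_\infty\leq2\pi b\|E\|_\infty$. Therefore
\[
\|E\|_\infty\leq\sup_p|E(\delta p)|+\pi b\delta\sqrt D\,\|E\|_\infty,
\]
and the theorem follows once $\pi b\delta\sqrt D\leq1/2$.
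\end{proof}

\begin{remark}
For the one-bit alphabet $\{-1,1\}$, the exponent $\log_2\kappa$ tends to $1-\frac12\log_2\e=0.2786\ldots$ as $A\to0$. The exponent $0.102$ of \cite{DGK} requires an amplitude of about $0.05$. Ours exceeds $0.26$ at $A=0.05$ and still exceeds $0.104$ at $A=1/2$. The comparison is unaffected by measuring $\lambda$ against the kernel rather than the signal, because the transition band of $g$ can be arbitrarily narrow. For $K=3$ and $K=4$, the limiting exponents exceed $0.62$ and $0.91$. For every $K$, the limiting exponent is within $\log_2\e<1.45$ bits of the entropy bound $\log_2K$.
\end{remark}

\section{Quantization for spectral super-resolution}
\label{sec:sr}

We return to the setting of \cite{GL}. The data are the Fourier coefficients $\hat\mu(p)=\int_\T e^{-2\pi ipt}\,d\mu(t)$ of a complex measure for $0\leq p<M$, and the alphabet is $\calZ_K+i\calZ_K$. Beta-quantization gains a factor that is exponentially small in $\lambda$ by condensing the data to $M/\lambda$ coefficients of a re-weighted measure. The required separation of the atoms therefore grows by the factor $\lambda$.

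Suppose instead that $\mu$ is known to be supported in a nonempty closed set $\Omega_0=-\Omega_0$ of small measure, such as a field of view or a list of occupied channels. We show that exponential accuracy then costs only a number of coefficients that does not depend on $M$. No assumption is made on the number or the separation of the atoms.

\begin{theorem}
\label{thm:sr}
Let $\tau>0$, and suppose that the closed $\tau$-neighborhood of $\Omega_0$ has measure at most $1/\lambda$. Let $k:=\lceil\lambda\log\kappa\rceil$ and $R:=\lceil k/\tau\rceil$. There are a causal quantizer and a filter $\varphi$ with the following property. Let $M>2R$, let $\mu$ be supported in $\Omega_0$ with $\|\mu\|_\TV\leq A$, and let $q$ be obtained by quantizing the real and imaginary parts of $\hat\mu(0),\dots,\hat\mu(M-1)$ separately. Then
\[
\Big|\hat\mu(p)-\sum_{|n|\leq R}\varphi_nq_{p-n}\Big|\leq27K\sqrt R\,\kappa^{-\lambda}\quad\text{for}\quad R\leq p<M-R .
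\]
\end{theorem}

\begin{proof}
Let $\Omega'$ be the closed $\tau/2$-neighborhood of $\Omega_0$. Let $\hat\varphi$ be the convolution of the indicator function of $\Omega'$ with $k$ copies of the uniform probability measure on $[-\tau/(2k),\tau/(2k)]$. Then $\hat\varphi$ is real and even, equals $1$ on $\Omega_0$, and satisfies $|\supp\hat\varphi|\leq1/\lambda$. If $c_n$ are the Fourier coefficients of the indicator function, then $\|c\|_2\leq1$ and
\[
|\varphi_n|\leq|c_n|\min\Big(1,\frac R{\pi|n|}\Big)^k .
\]
By the Cauchy--Schwarz inequality,
\[
\eta:=\sum_{|n|>R}|\varphi_n|\leq\sqrt{2R}\,\pi^{-k}\leq\sqrt{2R}\,\kappa^{-\lambda}\quad\text{and}\quad\|\varphi\|_1\leq\sqrt{2R+1}+\frac{\sqrt{2R}}{\pi}\leq3\sqrt R .
\]

We use the quantizer that Theorem \ref{thm:main} provides for $\varphi$, and continue its input by zeros after the $M$ samples. The complex error $w$ satisfies
\[
\|w\|_\infty\leq2\sqrt2\,K\quad\text{and}\quad\|\varphi*w\|_\infty\leq15\sqrt2\,K\sqrt R\,\kappa^{-\lambda}.
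\]
Since $\hat\varphi=1$ on the symmetric set $\Omega_0$, we have $\varphi*\hat\mu=\hat\mu$. For $R\leq p<M-R$, it follows that
\[
\Big|\hat\mu(p)-\sum_{|n|\leq R}\varphi_nq_{p-n}\Big|\leq\Big|\sum_{|n|\leq R}\varphi_nw_{p-n}\Big|+A\eta\leq\|\varphi*w\|_\infty+(2\sqrt2+1)K\eta .
\]
Finally, $15\sqrt2+(2\sqrt2+1)\sqrt2<27$.
\end{proof}

\begin{remark}
The filtered data are $M-2R$ consecutive Fourier coefficients of $\mu$ itself, with noise of $\ell^2$ norm at most $27K\sqrt{MR}\,\kappa^{-\lambda}$. They can be given directly to total variation minimization, ESPRIT or any other robust algorithm. For example, if $\Omega_0$ is an arc of length $1/(2\lambda)$ centered at $0$, we can take $\tau=1/(4\lambda)$ and $R=O(\lambda^2\log K)$. This complements the results of \cite{GL}, which require no knowledge of the support.
\end{remark}

\section{Fundamental limits}
\label{sec:lower}

We first show that the base $\kappa$ in Theorem \ref{thm:main} cannot be replaced by a number larger than $K$. This holds even if the alphabet may be chosen freely and the quantizer sees the whole input in advance. For a filter $\varphi$ and a finite alphabet $\calA\subset\R$, define
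\[
\calE(\varphi,\calA):=\sup_{y\in[-A,A]^\Z}\ \inf_{q\in\calA^\Z}\|\varphi*(y-q)\|_\infty .
\]
The next theorem is the usual entropy bound (cf. \cite{G03,KW}), stated for a general spectrum.

\begin{theorem}
\label{thm:entropy}
Suppose $|\hat\varphi|\geq1$ on an open set of measure $1/\lambda$. For every alphabet $\calA$ with $K$ elements,
\[
\calE(\varphi,\calA)\geq A\sqrt{\frac2{\pi\e\lambda}}\ K^{-\lambda}.
\]
\end{theorem}

\begin{proof}
Fix $\epsilon>\calE(\varphi,\calA)$. Given $y\in[-A,A]^N$, extend it by zero and choose $q$ with $\|\varphi*(y-q)\|_\infty\leq\epsilon$. Let $w$ be the $N$-periodic sequence that agrees with $y-q$ on $\{0,\dots,N-1\}$. Both $w$ and $y-q$ are bounded by $b:=A+\max_{a\in\calA}|a|$. Hence
\[
|(\varphi*w)_p|\leq\epsilon+2b\,\eta_R(\varphi)\quad\text{for}\quad R\leq p<N-R,
\]
and the other $2R$ entries in a period are at most $b\|\varphi\|_1$. Taking $R=\lceil\sqrt N\rceil$, we see that the $\ell^2$ norm of $\varphi*w$ over a period is at most $(\epsilon+o(1))\sqrt N$, uniformly in $y$.

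Let $P$ be the orthogonal projection of $\R^N$ onto the frequencies $j/N$ with $|\hat\varphi(j/N)|\geq1$. Its rank satisfies $d\geq(1/\lambda-o(1))N$, and $\|Pw\|_2\leq(\epsilon+o(1))\sqrt N$. Therefore $P([-A,A]^N)$ is covered by $K^N$ balls of this radius.

The $d$-dimensional volume of $P([-A,A]^N)$ is $(2A)^d$ times the sum of the absolute values of the maximal minors of a $d\times N$ matrix with orthonormal rows. By the Cauchy--Binet formula the squares of these minors sum to $1$, so the volume is at least $(2A)^d$. The unit ball has volume at most $(2\pi\e/d)^{d/2}$. Comparing volumes gives
\[
2A\leq K^{N/d}\,(\epsilon+o(1))\sqrt{2\pi\e N/d}\,.
\]
We conclude by letting $N\to\infty$ and then $\epsilon\downarrow\calE(\varphi,\calA)$.
\end{proof}

For the low-pass filter, the criterion \eqref{eq:l1} already gives exponential accuracy. Our last result shows that this depends on the shape of the spectrum. In general, greedy modulators that obey \eqref{eq:l1} cannot guarantee more than first-order accuracy, whatever their order.

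\begin{theorem}
\label{thm:greedy}
For every integer $L\geq2$, there is a filter $\varphi$ with $\|\varphi\|_1=1$ and $|\supp\hat\varphi|\leq4K/L$ such that every $h$ satisfying \eqref{eq:l1} has
\[
\|\varphi*h\|_1\geq\frac1{2L}.
\]
If $A\geq1$, then the worst-case value of $\|\varphi*(y-q)\|_\infty$ under the greedy rule \eqref{eq:greedy} is also at least $1/(2L)$.
\end{theorem}

\begin{proof}
Let $\Lambda$ be the $1$-periodic function that equals $(1-L|t|)_+$ for $|t|\leq1/2$. Its Fourier coefficients lie in $[0,1/L]$, the zeroth equals $1/L$, and those at nonzero multiples of $L$ vanish. Define
\[
\hat\varphi(t):=\frac1{2K}\sum_{j=0}^{2K-1}\Lambda(L^jt).
\]
Each term is supported in a set of measure $2/L$. Since $\varphi_n\geq0$, we have $\|\varphi\|_1=\hat\varphi(0)=1$. For $n\neq0$, the $j$-th term contributes to $\varphi_n$ only if $L^j$ divides $n$ and $L^{j+1}$ does not, which happens for at most one $j$. Thus $\varphi_0=1/L$, and $\varphi_n\leq1/(2KL)$ for $n\neq0$. By \eqref{eq:l1},
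\[
(\varphi*h)_0=\varphi_0+\sum_{k\geq1}h_k\varphi_{-k}\geq\frac1L-\frac\alpha{2KL}\geq\frac1{2L}.
\]

Now let $A\geq1$ and $0<t<1$. For $n\geq0$, set $q_n:=\round(-th_n)$ and $y_n:=q_n+th_n$. Since $|h_n|\leq K$, we have $|y_n|\leq1\leq A$. By induction, the greedy rule applied to $y$ produces this sequence $q$, with $u_0=t$ and $u_n=0$ for $n\geq1$. Its error at time $0$ is $t(\varphi*h)_0\geq t/(2L)$, and we let $t\uparrow1$.
\end{proof}

With $\lambda:=L/(4K)$, the bound in Theorem \ref{thm:greedy} is $1/(8K\lambda)$. For the same filter, alphabet and inputs, convex feedback has error at most $5K\kappa^{-\lambda}$.

\end{document}
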